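# From DiPerna–Lions solutions of the Boltzmann equation to singular incompressible Euler flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limit of the hard-sphere Boltzmann equation
$$\varepsilon\partial_tF+v\cdot\nabla_xF=\frac1{\kappa\varepsilon}Q(F,F)\tag{0.1}$$
toward solutions of the incompressible Euler equations
$$\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\tag{0.2}$$
that are not Lipschitz continuous. The results concern arbitrary DiPerna–Lions renormalized solutions. In two and three dimensions we close the moment equations with an error that is a power of the Mach number $\varepsilon$, for Reynolds numbers $1/\kappa$ and times as large as a small power of $1/\varepsilon$. In two dimensions this gives the Euler limit for vorticity in $L^p$, $1\le p<\infty$, with strong convergence of the coarse-grained kinetic vorticity. It also gives the limit for vortex sheets of distinguished sign and for positive point vortices. For Yudovich flows we prove the limit, with a rate, in every scaling $\kappa\to0$. The main new tool is a rigidity estimate for the entropy dissipation, valid at arbitrarily high density.

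***Introduction.*** The kinetic part of Hilbert's sixth problem asks for a derivation of fluid equations from the Boltzmann equation. In (0.1), $F(t,x,v)\ge0$ is a density on $\mathbb T^3\times\mathbb R^3$, the Strouhal and Mach numbers equal $\varepsilon$, and the Knudsen number equals $\kappa\varepsilon$. For hard spheres,
$$Q(F,F)=\iint(F'F'_*-FF_*)\,\mathsf b\,d\sigma\,dv_*,\qquad \mathsf b=|(v-v_*)\cdot\sigma|,$$
with $v'=v-((v-v_*)\cdot\sigma)\sigma$ and $v'_*=v+v_*-v'$. Put
$$M_u(v)=(2\pi)^{-3/2}e^{-|v-\varepsilon u|^2/2},\qquad M=M_0.$$
If $F\approx M_u$, then formally $u$ solves the Navier–Stokes equations with viscosity $\nu=\eta_0\kappa$, where $\eta_0>0$ is a constant. It solves (0.2) when $\kappa\to0$.

For fixed $\kappa$, the program of Bardos–Golse–Levermore [BGL], continued by Lions–Masmoudi [LM], was completed by Golse–Saint-Raymond [GS]; see Levermore–Masmoudi [LeM] for the torus. Every family of renormalized solutions [DL1] has Leray solutions as its limit points. The proofs rest on compactness and do not say how small $\kappa$ may be in terms of $\varepsilon$.

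For $\kappa\to0$, Saint-Raymond [SR] proved that renormalized solutions converge to dissipative solutions of (0.2). This identifies the limit when the Euler flow is Lipschitz. Kim–La [KL] singled out the non-Lipschitz case as an open problem. They constructed special solutions of (0.1) whose vorticity converges in $L^p$, from data mollified at a scale that shrinks extremely slowly. Bae–Kim [BK] dispensed with the asymptotic expansion and reached Delort's vortex sheets on $\mathbb R^2$. They too work with regular solutions, and their estimates grow triple exponentially in the size of the initial kinetic vorticity. Neither work treats general renormalized solutions.

### A. Main Theorems

Write
$$H(F|M_u)=\iint\Big(F\log\frac F{M_u}-F+M_u\Big)dv\,dx,\qquad \mathsf D=\iiint\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2\mathsf b\,d\sigma\,dv_*\,dv.$$
The usual entropy dissipation is at least $\mathsf D$.

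**Definition 1.** A *renormalized solution* is a function $0\le F\in C([0,\infty);L^1)$ with $H(F(0)|M)<\infty$ and the following two properties. With $G=F/M$, for every $\beta\in C^1$ with compactly supported derivative,
$$(\varepsilon\partial_t+v\cdot\nabla_x)\beta(G)=\frac{\beta'(G)}{\kappa\varepsilon M}Q(F,F).$$
For every $t$,
$$H(F(t)|M)+\frac1{\kappa\varepsilon^2}\int_0^t\!\!\int\mathsf D\le H(F(0)|M).\tag{0.3}$$
The solution is *planar* if it does not depend on $x_3$. It is *conservative* if local conservation of mass holds and
$$\varepsilon\partial_t\int vF\,dv+\operatorname{div}\Big(\int v\otimes vF\,dv+\mathfrak m\Big)=0$$
for a nonnegative symmetric matrix measure $\mathfrak m(t)$, with $\frac12\int\operatorname{tr}\mathfrak m(t)$ added to the left side of (0.3) for almost every $t$.

Conservative renormalized solutions exist for all data of finite relative entropy, on $\mathbb T^3$ and on $\mathbb T^2$ [DL1, LM].

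**Definition 2.** The kinetic density and velocity are $\rho=\int F\,dv$ and $u_B=\varepsilon^{-1}\int vF\,dv$. For planar solutions the kinetic vorticity is $\omega_B=\operatorname{curl}(\underline u_B*\varphi_\kappa)$. Here $\underline u_B$ consists of the first two components, and $\varphi_\ell$ is a standard even mollifier at scale $\ell$.

Some coarse-graining is needed, since $u_B$ is only known to be integrable. The scale $\kappa$ lies far below the viscous scale $\sqrt\kappa$.

*The first theorem closes the moment equations at polynomially large Reynolds number. It needs no preparation of the data and no reference flow.*

**Theorem 1** (Informal statement of Theorem 4: Closure). *There is $\alpha>0$ with the following property. Let $\kappa\ge\varepsilon^\alpha$, and let $F$ be any renormalized solution with $H(F(0)|M)\le\varepsilon^{2-\alpha}$. Then the coarse-grained solenoidal part of $u_B$ satisfies the Navier–Stokes equations and Leray's energy inequality, up to errors $\varepsilon^\alpha$, until time $\varepsilon^{-\alpha}$.*

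*The second theorem concerns planar flows below the Yudovich class.*

**Theorem 2** (Informal statement of Theorem 6: Singular Euler Flows). *Let $\kappa\to0$ no faster than a small power of $\varepsilon$. Planar renormalized solutions with well-prepared data converge, for all times and along subsequences, to*

- *Lagrangian Euler solutions if $\omega_0\in L^p$, $1\le p<\infty$, with $\omega_B\to\omega$ strongly in $C_tL^p_x$;*
- *Delort solutions if $\omega_0$ is a vortex sheet of distinguished sign;*
- *the Helmholtz–Kirchhoff dynamics if $\omega_0$ consists of positive point vortices.*

*The unregularized datum $M_{u_0}$ is allowed whenever $u_0\in H^s$ for some $s>0$, in particular for every $p>1$.*

*The third theorem removes all restrictions on the scaling in Yudovich's uniqueness class.*

**Theorem 3** (Informal statement of Theorem 7: Every Scaling). *Let $u$ be a Yudovich or localized Yudovich solution, and let $\kappa\to0$ in any way. If $\varepsilon^{-2}H(F(0)|M_{u(0)})\to0$, then every conservative renormalized solution converges to $u$ with an explicit rate. The Boltzmann solutions need not be planar.*

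**Remark 1.** A diagonal argument based on [GS, LeM] gives convergence for some unspecified, slowly vanishing $\kappa(\varepsilon)$. Stability estimates around a rough Navier–Stokes flow lose a factor $\exp(\kappa^{-C})$, so they stop at logarithmic Reynolds numbers. The losses in Theorems 1 and 2 are only polynomial.

**Remark 2.** The exponents in Theorems 1 and 2 are small, and we have not optimized them. In particular, Theorem 2 does not cover the whole range $\kappa\gg\varepsilon^{1/2}$ of the special solutions in [KL]. We do not know whether it holds in every scaling. It makes no uniqueness claim; see [HQSZ] for non-uniqueness with $L^p$ vorticity.

### B. Novelties, difficulties and idea

There are three difficulties.

First, *a renormalized solution may contain clusters of arbitrarily high density.* The entropy bound allows them a mass of almost $\varepsilon^2$. Their exchange of momentum with the rest of the gas is a borderline term in [GS], and it is multiplied by $\kappa^{-1/2}$ in the Euler scaling. We renormalize in a window $|G-1|\le\delta$ whose width is a power of $\varepsilon$. We then prove that, inside a cluster, either few velocities lie in the window or the dissipation is large (Lemma 2). The proof freezes one velocity of the cluster, which turns detailed balance into the equation of orthogonal additivity [GuS]. This estimate is what makes the closure error polynomial.

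Second, *the Navier–Stokes flow may be exponentially unstable.* We therefore do not compare $F$ with a flow chosen in advance. We build a smooth flow that is relaxed toward the low modes of $u_B$, as in continuous data assimilation [AOT]. The relaxation force turns out to be smaller than any prescribed power of $\kappa$, so it does not disturb the vorticity.

Third, *for very small $\kappa$ there is no useful viscosity.* In Theorem 3 we modulate the entropy by a mollification of $u$ whose scale grows in time. This is in the spirit of the losing estimates of Bahouri–Chemin [BaC]. For related results on the fluid equations, see [DIS].

The overall scheme of Section 2 (renormalization, relaxation, averaging) is that of [BGL, GS]. The treatment of sound waves comes from [LM], and the modulated entropy from [LM, SR].

### Notations

For functions of $v$ we put $\langle\xi\rangle=\int\xi M\,dv$ and $\|\xi\|^2=\langle\xi^2\rangle$. The projection $\mathbf P$ is the orthogonal one onto $\operatorname{span}\{1,v,|v|^2\}$. We write
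$$[\xi]=\xi'+\xi'_*-\xi-\xi_*,\qquad d\mu=\mathsf b\,MM_*\,d\sigma\,dv_*\,dv,\qquad A=v\otimes v-\tfrac13|v|^2I.$$
For a density $F=MG$ we put
$$g=\sqrt G-1,\quad q=\sqrt{G'G'_*}-\sqrt{GG_*},\quad h=\langle G\log G-G+1\rangle,\quad a=\langle G\,\mathbf 1_{G>3}\rangle.$$
Thus $\mathsf D=\int q^2d\mu$. In the space variable, $\mathbb P$ is the Leray projection and $\Pi_N$ is the projection onto the Fourier modes $|k|\le N$. Lebesgue norms involving $v$ use the measure $M\,dv$.

## 1. Estimates in the velocity variable

In this section $F\ge0$ is a function of $v$ alone.

### 1.1. Relaxation

Let $d\tilde\mu=(1+|v-v_*|)^{-1}d\mu$. We use the spectral gap estimate [BM]
$$\|\xi-\mathbf P\xi\|^2\le C\int[\xi]^2d\tilde\mu.\tag{1.1}$$

**Lemma 1.** *We have $\|g\|^2\le h$ and $a\le Ch$. Moreover, for every $R\ge1$,*
$$\|g-\mathbf Pg\|\le C(\sqrt{\mathsf D}+\|g\|^2),\tag{1.2}$$
$$\langle(1+|v|^2)G\,\mathbf 1_{G>3}\rangle\le CR^2h+Ce^{-R^2/8},\tag{1.3}$$
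$$\langle(1+|v|)|G-1|\rangle\le C(\sqrt h+h),\qquad|\langle AG\rangle|\le C(h+\sqrt{\mathsf D}).\tag{1.4}$$

*Proof.* We have $(\sqrt z-1)^2\le z\log z-z+1$ for $z\ge0$, and $z\log z\le C(z\log z-z+1)$ for $z\ge3$. This gives the first two claims. Since $[g]=q-g'g'_*+gg_*$, (1.1) gives (1.2), as in [GS].

Where $G>3e^{|v|^2/4}$, the quantity $(1+|v|^2)G$ is bounded by a multiple of the integrand of $h$. On the complementary set, splitting at $|v|=R$ gives (1.3).

On that complementary set, $|g|\le Ce^{|v|^2/8}$. Its contribution to $\langle(1+|v|)g^2\rangle$ is therefore at most $C\|g\|$. Writing one factor $g$ as $\mathbf Pg+(g-\mathbf Pg)$, its contribution to $\langle|v|^2g^2\rangle$ is at most $C\|g\|^2+C\|g-\mathbf Pg\|$. Now (1.4) follows from $G-1=2g+g^2$, $\mathbf PA=0$ and (1.2). ∎

### 1.2. Rigidity of the entropy dissipation

**Lemma 2.** *There are absolute constants $K\ge1$ and $\Lambda_*$ with the following property. If $\Lambda\ge\Lambda_*$ and*
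$$\langle\mathbf 1_{|G-1|\le2\Lambda^{-K}}\rangle\ge\Lambda^{-1},\qquad a\ge\Lambda^{-1},\qquad h\le\Lambda a,$$
*then $\mathsf D\ge\Lambda^{-K}a$.*

No upper bound on $a$ is assumed.

*Proof.* Suppose $\mathsf D<\Lambda^{-K}a$. Put $\tau=\Lambda^{-j}$. We choose $j$ large, then $K$ large, then $\Lambda_*$ large. Call a quantity *negligible* if it is at most $\Lambda^C\tau^c$, with $C,c>0$ independent of $j$ and $K$.

*Step 1. Choice of a velocity and a plane.* Pick $v_0$ at random with law $a^{-1}F\mathbf 1_{G>3}\,dv$. By (1.3) with $R=1$ and the hypotheses, the means of $|v_0|^2$ and $\log G(v_0)$ are at most $C\Lambda$. Hence, with probability $1-O(\Lambda^{-1})$,
$$|v_0|\le\Lambda,\qquad 1\le L:=\log G(v_0)\le\Lambda^2,\qquad F(v_0)\ge a\Lambda^{-4},$$
$$\iint\big(\sqrt{F'F'_*}-\sqrt{F(v_0)F_*}\big)^2\mathsf b\,d\sigma\,dv_*\le\Lambda^{1-K}F(v_0).$$
Fix such a $v_0$. Note that $|\log a|\le2\Lambda^2$. Let
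$$E=\{v:\ |G-1|\le2\Lambda^{-K},\ M\ge\Lambda^{-2}\}.$$
It lies in $\{|v|\le\Lambda\}$ and has Lebesgue measure at least $\Lambda^{-1}$. From now on we take $v_0$ as the origin and write $z=v_*-v_0$.

Let $\Pi$ be a uniformly distributed plane through the origin. Let $z\in\Pi$, and let $\sigma\in\Pi$ make the angle $\vartheta$ with $z$. Then
$$dv_*=c|z|\,d\Pi\,dz,\qquad\mathsf b\,d\sigma\,dv_*=c'|z|^2|\sin2\vartheta|\,d\Pi\,dz\,d\vartheta.$$
Identify $\Pi$ with $\mathbb C$ and put $w=e^{2i\vartheta}$. The outgoing velocities are $z^\pm=\frac12(1\pm w)z$.

The area of $E\cap\Pi$ has mean at least $c\Lambda^{-2}$ and is at most $\pi\Lambda^2$. So it exceeds $\Lambda^{-3}$ with probability at least $\Lambda^{-5}$. Also $\int F\le3+a\le4\Lambda a$. By Chebyshev's inequality we can fix a plane for which
$$|E\cap\Pi|\ge\Lambda^{-3},\qquad\int_\Pi|z|F\,dz\le\Lambda^Ca,$$
$$\iint|z|^2|1-w^2|\Big(\sqrt{F(z^+)F(z^-)/F(0)}-\sqrt{F(z)}\Big)^2dz\,dw\le\Lambda^{C-K}.$$
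The rest of the proof takes place in this plane.

*Step 2. A lower bound on a disc.* Call a pair $(z,w)$ with $|z|\le2\Lambda$ *regular* if
$$|z|,\ |1\pm w|\ge\tau,\qquad F(z^\pm)\le\tau^{-5}a,\qquad\Big|\sqrt{F(z^+)F(z^-)/F(0)}-\sqrt{F(z)}\Big|\le\tau^{20}.$$
The irregular pairs have negligible measure. For the second condition, note that $\{|z|\ge\tau^2/2,\ F>\tau^{-5}a\}$ has area at most $\Lambda^C\tau^3$, while $z\mapsto z^\pm$ has Jacobian at least $\tau^2/4$. For the third, take $K$ large.

If $(z,w)$ is regular and $F(z)\ge\tau^{20}$, then
$$F(z^+)F(z^-)=F(0)F(z)\big(1+O(\tau^{10})\big),\qquad F(z^\pm)\ge\tau^6F(z).\tag{1.5}$$

Some sector of aperture $\theta=\Lambda^{-5}$ contains a part of $E$ of area at least $c\theta\Lambda^{-3}$. Divide this part, by distance to the origin, into inner, middle and outer pieces of equal area. The middle piece has radial width at least $c\Lambda^{-4}$, which is much larger than $\Lambda\theta^2$. So, for every $z_0$ in the outer piece, the disc $\mathcal B$ with diameter $[0,z_0]$ contains the inner piece. In particular
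$$|E\cap\mathcal B|\ge\Lambda^{-C}.\tag{1.6}$$

Consider the triples $(z_0,w_1,w_2)$ for which $(z_0,w_1)$ or $(\frac12(1+w_1)z_0,w_2)$ is irregular. They have negligible measure: discard $|1+w_1|\le\tau^{1/3}$ and change variables. Fix $z_0$ in the outer piece so that the corresponding set of $(w_1,w_2)$ is negligible. Since $F(z_0)\ge\tau$, two applications of (1.5) give
$$F\big(\tfrac14(1+w_1)(1+w_2)z_0\big)\ge\tau^{13}$$
for all other $(w_1,w_2)$.

The map $(w_1,w_2)\mapsto\frac14(1+w_1)(1+w_2)z_0$ is $C\Lambda$-Lipschitz, and its image contains $\mathcal B$. Indeed, it equals $\cos\vartheta_1\cos\vartheta_2\,e^{i(\vartheta_1+\vartheta_2)}z_0$. For fixed $\vartheta_1+\vartheta_2=\vartheta$ with $|\vartheta|<\pi/2$, the product of cosines takes every value between $0$ and $\cos\vartheta$. Therefore $F\ge\tau^{13}$ on $\mathcal B$ outside a set of negligible area.

*Step 3. The functional equation.* Let $\psi$ be $\log G$ truncated to $[-\Lambda^3,\Lambda^3]$. If $(z,w)$ is regular and $F(z)\ge\tau^{13}$, then (1.5) shows that no truncation occurs at $z$ or $z^\pm$. Since $\log M$ is a collision invariant, the function
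$$e(z,w)=\psi(z^+)+\psi(z^-)-\psi(z)-L$$
is then $O(\tau^{10})$. As $|e|\le4\Lambda^3$ everywhere, $e$ is negligible in $L^2(\mathcal B\times\mathbb S^1)$.

Replace the parameter $w$ by the absolute angle $\gamma$ of the line through $z^+$. Then $z^+$ and $z^-$ are the projections of $z$ on the directions $e^{i\gamma}$ and $ie^{i\gamma}$. The mixed derivative in these two directions,
$$\cos2\gamma\ \partial_1\partial_2+\tfrac12\sin2\gamma\ (\partial_2^2-\partial_1^2),$$
annihilates both $\psi(z^+)$ and $\psi(z^-)$. Apply it to $e$, and integrate in $\gamma$ against $\cos2\gamma$ and $\sin2\gamma$. It follows that $\partial_1\partial_2\psi$ and $(\partial_1^2-\partial_2^2)\psi$ are negligible in $H^{-2}(\mathcal B)$.

Every third derivative of $\psi$ is a combination of first derivatives of these two expressions. Nečas's inequality [N] states that the $L^2$ distance from $\psi$ to the polynomials of degree at most two is bounded by $C\|\nabla^3\psi\|_{H^{-3}}$. The radius of $\mathcal B$ lies between $\Lambda^{-C}$ and $\Lambda$. So $\|\psi-P\|_{L^2(\mathcal B)}$ is negligible for some such polynomial $P$.

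On $E\cap\mathcal B$ we have $|\psi|\le3\Lambda^{-K}$. Hence $|P|$ is negligible on a subset $E'\subset\mathcal B$ of area at least $\Lambda^{-C}$, by (1.6). The Remez inequality [BG],
$$\sup_{\mathcal B}|P|\le C(|\mathcal B|/|E'|)^2\sup_{E'}|P|,$$
shows that $\|\psi\|_{L^2(\mathcal B)}$ is negligible.

Finally, if $z$ is near $z_0/2$ and $w$ is near $i$, then $z$, $z^+$ and $z^-$ all lie in $\mathcal B$. Averaging $e$ over these pairs shows that $L$ is negligible. For large $j$ this contradicts $L\ge1$. ∎

## 2. Quantitative closure of the moment equations

Let $F$ be a renormalized solution with
$$H(F(0)|M)\le\varepsilon^{2-\alpha},\qquad\varepsilon^\alpha\le\kappa\le1,\qquad T=\varepsilon^{-\alpha}.\tag{2.1}$$
With $K$ from Lemma 2, define
$$\Lambda=\varepsilon^{-1/(600K^2)},\quad\delta=\Lambda^{-K},\quad\delta_0=\delta^{6K}=\varepsilon^{1/100},\quad N=\Lambda^{1/20},\quad R=\log\frac1\varepsilon.$$
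We write $X\preceq Y$ if $X\le\varepsilon^{-C\alpha}Y$ for small $\varepsilon$, with an absolute constant $C$. This absorbs powers of $\kappa^{-1}$, $T$ and $R$. The exponent $\alpha$ is chosen last, small compared with all other exponents.

Time integrals are over $[0,T]$. All bounds hold equally on $[0,T+2]$, which we use when shifting along characteristics. Gaussian tails $|v|>R$ are $O(\varepsilon^{10})$. Put $a_1=\langle(1+|v|)G\mathbf 1_{G>3}\rangle$. By (0.3) and (1.3),
$$\sup_t\int(h+a_1)\,dx\preceq\varepsilon^2,\qquad\iint\mathsf D\preceq\varepsilon^4.\tag{2.2}$$
We shall also use
$$|G'G'_*-GG_*|\le q^2+2|q|\sqrt{GG_*}.\tag{2.3}$$

### 2.1. Averaging

Let $\mathcal T=\varepsilon\partial_t+v\cdot\nabla_x$. For a bounded function $\Phi$ supported in $|v|\le R$ and for $0<s\le1$, put
$$\Phi^s(t,x,v)=\frac1s\int_0^s\Phi(t+\varepsilon s',x+s'v,v)\,ds'.$$
Then
$$|\Phi-\Phi^s|\le\int_0^s|\mathcal T\Phi|(t+\varepsilon s',x+s'v,v)\,ds'.\tag{2.4}$$
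For $\zeta(v)$ of polynomial growth and $N'\ge1$,
$$\|(1-\Pi_{N'})\langle\zeta\Phi^s\rangle\|_{L^2}^2\preceq\frac{\|\Phi\|_{L^2}^2}{sN'},\qquad\|\Pi_{N'}\langle\Phi^s\rangle\|_{L^\infty}\le CN'^3\sup_t\|\Phi(t)\|_{L^1}.\tag{2.5}$$
The second bound is Bernstein's inequality. The first is the averaging lemma of [GLPS]. Indeed, $\Phi\mapsto\Phi^s$ has a multiplier bounded by $C\min\{1,(s|\varepsilon\tau+k\cdot v|)^{-1}\}$, whose square has $M$-integral at most $C/(s|k|)$.

### 2.2. Particles far from equilibrium

At each $(t,x)$ let
$$\mathcal N=\{|v|\le R,\ |G-1|\le\delta\},\qquad n=\langle\mathbf 1_{\mathcal N^c}\rangle,\qquad p=\langle\mathbf 1_{|G-1|\le2\delta}\rangle.$$

**Lemma 3.** $\displaystyle\iint(n+pa_1)\preceq\varepsilon^2\Lambda^{-1/2}$.

*Proof.* By the Cauchy–Schwarz inequality and (1.3), it suffices to prove $\iint(n+pa)\preceq\varepsilon^2\Lambda^{-1}$.

*Step 1. Points close to equilibrium.* Let $\mathcal G=\{(t,x):\|g\|\le\delta^2\}$. On $\mathcal G$ we have $|\mathbf Pg|\le\delta/10$ for $|v|\le R$. If $|G-1|>\delta$, then $|g|\ge\delta/3$, so $|g|\le2|g-\mathbf Pg|$ for such $v$. By (1.2),
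$$n+a\le C\delta^{-2}\|g-\mathbf Pg\|^2+C\varepsilon^{10}\le C\delta^{-2}(\mathsf D+\delta^4h)+C\varepsilon^{10}\quad\text{on }\mathcal G.$$
Thus $\iint_{\mathcal G}(n+a)\preceq\delta^2\varepsilon^2$.

*Step 2. Most velocities are near equilibrium at most points.* Let $\Phi=\phi(G)\mathbf 1_{|v|\le R}$. Here $0\le\phi\le1$, $|\phi'|\le C/\delta_0$, $\phi(z)=0$ for $|z-1|\le\delta_0/2$, and $\phi(z)=1$ for $|z-1|\ge\delta_0$. Then $\sup_t\|\Phi\|_{L^1}\preceq\varepsilon^2\delta_0^{-2}$. Splitting at $G_*=3$ gives
$$\int\mathbf 1_{\phi'(G)\ne0}\mathbf 1_{|v|\le R}\,GG_*\,d\mu\le CR(\delta_0^{-2}h+a_1).$$
So (2.2) and (2.3) give $\|\mathcal T\Phi\|_{L^1}\preceq\varepsilon^2\delta_0^{-2}$.

Apply (2.4) and (2.5) with $s=\varepsilon^{1/4}$ and $N'=\varepsilon^{-1/2}$. They decompose $\langle\Phi\rangle$ into three terms. The first has $L^1$ norm $\preceq\varepsilon^{9/4}\delta_0^{-2}$. The second has squared $L^2$ norm $\preceq\varepsilon^{9/4}\delta_0^{-2}$. The third is bounded by $\delta_0/4$. Therefore $\mathcal Z=\{\langle\Phi\rangle\ge\delta_0\}$ satisfies
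$$|\mathcal Z|\preceq\varepsilon^{9/4}\delta_0^{-4}\le\varepsilon^2\delta^2.$$

*Step 3. The measure of $\mathcal G^c$.* Outside $\mathcal Z$ we have $\langle\mathbf 1_{|G-1|>\delta_0}\rangle\le2\delta_0$, and hence $\|g\|^2\le C\delta_0+a$. So $a\ge\delta^4/2$ on $\mathcal G^c\setminus\mathcal Z$.

Apply Lemma 2 there, with $\delta^{-6}$ in place of $\Lambda$. Either $h\ge\delta^{-2}/2$ or $\mathsf D\ge\delta_0\delta^4/2$. By (2.2), $|\mathcal G^c|\preceq\varepsilon^2\delta^2$. This bounds the integral of $n$ over $\mathcal G^c$, and that of $pa$ over $\mathcal G^c\cap\{a\le1\}$.

*Step 4. Dense points.* If $a\ge1$, Lemma 2 leaves three possibilities: $p<\Lambda^{-1}$, or $h>\Lambda a$, or $\mathsf D\ge\delta a$. In each case $pa\le Ch/\Lambda+\mathsf D/\delta$. Integrating and using (2.2) completes the proof. ∎

### 2.3. Conservation laws and the stress tensor

Choose $\beta$ with $\beta(z)=z-1$ for $|z-1|\le\delta$ and $\beta(z)=0$ for $|z-1|\ge2\delta$, such that $|\beta(z)|\le|z-1|$ and $|\beta'|\le C$. Put
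$$f=\beta(G)\mathbf 1_{|v|\le R},\qquad u=\varepsilon^{-1}\langle vf\rangle,\qquad\pi=\tfrac13\varepsilon^{-1}\langle|v|^2f\rangle,\qquad\mathbb S=\varepsilon^{-2}\langle Af\rangle.$$
We have $\|f\|^2\le2(1+C\delta)h$. Also $|G-1|\le Cg^2/\delta$ when $|G-1|>\delta$. Hence
$$\tfrac12\|u(t)\|_{L^2}^2\le(1+C\delta)\varepsilon^{-2}H(F(t)|M),\qquad\sup_t\|u_B-u\|_{L^1}\preceq\varepsilon/\delta.\tag{2.6}$$

Let $\chi$ be the indicator of the collisions whose four velocities all lie in $\mathcal N$, and put $\tilde q=\chi\,(G'G'_*-GG_*)$. Then $|\tilde q|\le2(1+\delta)|q|$.

We write $O_r(X)$ for a function whose $L^r_{t,x}$ norm is $\preceq X$. Let $\mathcal L$ be the linearized operator, $\mathcal L\xi=-\iint[\xi]\,\mathsf bM_*\,d\sigma\,dv_*$. Let $\hat A$ solve $\mathcal L\hat A=A$ with $\mathbf P\hat A=0$. We use the standard facts [BGL, GS] that $\hat A$ is even, grows polynomially, and satisfies
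$$\langle\hat A_{ij}A_{kl}\rangle=\eta_0\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big).$$
Set $\Sigma=\varepsilon^{-2}\int\hat A\tilde q\,d\mu$, which is $O_2(1)$, and $\mathbb Du=\nabla u+\nabla u^T-\frac23(\operatorname{div}u)I$.

**Lemma 4.** *In the sense of distributions,*
$$\partial_tu+\varepsilon^{-1}\nabla\pi+\operatorname{div}\mathbb S=O_1(\Lambda^{-1/4}),\tag{2.7}$$
$$\varepsilon\partial_t\pi+\tfrac53\operatorname{div}u=\operatorname{div}O_2(\delta)+O_1(\varepsilon),\tag{2.8}$$
$$\mathbb S=u\otimes u-\tfrac13|u|^2I-\Sigma+O_1(\delta),\tag{2.9}$$
$$\Sigma=\nu\,\mathbb Du+\kappa\,\partial_t\langle\hat Af\rangle+\operatorname{div}O_2(\delta)+O_1(\varepsilon).\tag{2.10}$$
*Moreover $\|u-\Pi_Nu\|_{L^2_{t,x}}\preceq N^{-1/4}$.*

*Proof. Step 1. The conservation defect.* Let $\gamma=\beta'(G)\mathbf 1_{|v|\le R}$, so that $\gamma=1$ when $\chi=1$. The renormalized equation reads $\mathcal Tf=S_1+S_2$, where
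$$S_2=\frac1{\kappa\varepsilon}\iint\tilde q\,\mathsf bM_*\,d\sigma\,dv_*,\qquad S_1=\frac1{\kappa\varepsilon}\iint\gamma(1-\chi)(G'G'_*-GG_*)\,\mathsf bM_*\,d\sigma\,dv_*.$$
By (2.2), $\|S_2\|_{L^2}\preceq\varepsilon$. Splitting at $G_*=3$ and using the symmetries of $\mu$,
$$\int|\gamma|(1-\chi)GG_*\,d\mu\le CR(n+pa_1)+C\varepsilon^{10}.$$
Then (2.3), the Cauchy–Schwarz inequality and Lemma 3 give $\|S_1\|_{L^1}\preceq\varepsilon^2\Lambda^{-1/4}$. Thus, for $\zeta$ of polynomial growth,
$$\langle\zeta\,\mathcal Tf\rangle=\frac1{\kappa\varepsilon}\int\zeta\tilde q\,d\mu+O_1(\varepsilon^2\Lambda^{-1/4}).\tag{2.11}$$
The integral vanishes for collision invariants, because $\chi$ is symmetric. The choice $\zeta=v$ gives (2.7).

*Step 2. Relaxation.* Since $f=G-1$ on $\mathcal N$ and $|f|\le2\delta$,
$$[f]+f'f'_*-ff_*=\tilde q+O(\delta)(1-\chi).\tag{2.12}$$
By (1.1), $\|f-\mathbf Pf\|^2\le C(\mathsf D+\delta^2h+\delta^2n)$. So $\|f-\mathbf Pf\|=O_2(\varepsilon\delta)$.

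Now take $\zeta=|v|^2/3$ in (2.11). Since $\mathbf P(v(|v|^2-5))=0$, we get (2.8). Take $\zeta=\hat A$. Since $\operatorname{div}\langle v\hat A\,\mathbf Pf\rangle=\varepsilon\eta_0\mathbb Du$, we get (2.10).

Finally $\langle Af\rangle=-\int\hat A[f]\,d\mu$. By (2.12) and Lemma 3,
$$\mathbb S=\varepsilon^{-2}\int\hat A(f'f'_*-ff_*)\,d\mu-\Sigma+O_1(\delta).$$
This quadratic form is bounded on $L^2(M\,dv)$, so replacing $f$ by $\mathbf Pf$ costs $O_1(\delta)$. For a collision invariant $\xi$ one has $\xi'\xi'_*-\xi\xi_*=-\frac12[\xi^2]$. The form therefore equals
$$\tfrac12\varepsilon^{-2}\langle A(\mathbf Pf)^2\rangle=u\otimes u-\tfrac13|u|^2I.$$
This proves (2.9).

*Step 3. Compactness.* By (2.4), $|f-f^s|\le e_1+e_2$, where $e_1,e_2\ge0$, $\|e_1\|_{L^1}\preceq s\varepsilon^2$ and $\|e_2\|_{L^2}\preceq s\varepsilon$. Since $|f-f^s|\le1$, we have $|f-f^s|^2\le2e_1+4e_2^2$. Together with (2.5), this gives
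$$\|u-\Pi_Nu\|^2_{L^2}\preceq s+(sN)^{-1}.$$
Choose $s=N^{-1/2}$. ∎

### 2.4. The closure theorem

For a time-dependent vector field put $\|\phi\|_*=\sup_t\|\phi\|_{H^4}+\int\|\partial_t\phi\|_{H^3}\,dt$.

**Theorem 4.** *There are absolute constants $\alpha,\varepsilon_0>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, let $F$ be a renormalized solution satisfying (2.1), and put $V=\mathbb P\Pi_Nu_B$. Then, for all $t\le T$ and all divergence-free $\phi$,*
$$\int_0^T\|u_B-\Pi_Nu_B\|_{L^1}\,dt\le\varepsilon^\alpha,\qquad\Big|\int(u_B-V)(t)\cdot\phi(t)\,dx\Big|\le\varepsilon^\alpha\|\phi(t)\|_{H^4},\tag{2.13}$$
$$\bigg|\int V\cdot\phi\,dx\,\Big|_0^t-\int_0^t\!\!\int\big(V\cdot\partial_t\phi+V\otimes V:\nabla\phi-\nu\nabla V:\nabla\phi\big)\bigg|\le\varepsilon^\alpha\|\phi\|_*,\tag{2.14}$$
$$\tfrac12\|V(t)\|_{L^2}^2\le\frac{H(F(t)|M)}{\varepsilon^2}+\varepsilon^\alpha,\qquad\frac{H(F(t)|M)}{\varepsilon^2}+\nu\int_0^t\|\nabla V\|_{L^2}^2\le\frac{H(F(0)|M)}{\varepsilon^2}+\varepsilon^\alpha.\tag{2.15}$$

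*Proof.* We show that all errors are $\preceq N^{-1/4}$, and then take $\alpha$ small. Write $\Pi_Nu=W+\nabla\psi$ with $W=\mathbb P\Pi_Nu$. By (2.6), $\sup_t\|V-W\|_{H^1}\preceq N^3\varepsilon/\delta$, so we may work with $W$.

The bounds (2.13) follow from (2.6), Lemma 4 and $\|\phi-\Pi_N\phi\|_{C^1}\le CN^{-1}\|\phi\|_{H^4}$. The first inequality in (2.15) follows from (2.6). From (2.7) and $\mathbb S=O_1(1)$ we get
$$\|\partial_tW\|_{L^1_tL^2_x}\preceq N^3,\qquad\|W\|_*\preceq N^6.$$

*Step 1. The equation.* Test (2.7) with $\Pi_N\phi$. Use (2.9) and (2.10), and integrate the term $\partial_t\langle\hat Af\rangle$ by parts. Then replace $u\otimes u:\nabla\Pi_N\phi$ by $\Pi_Nu\otimes\Pi_Nu:\nabla\phi$, using Lemma 4. This gives (2.14) for $W$, apart from the terms containing $\nabla\psi$.

Let $\pi_N$ be the mean-free part of $\Pi_N\pi$. By (2.7) and (2.8),
$$\varepsilon\partial_t\nabla\psi+\nabla\pi_N=r_1,\qquad\varepsilon\partial_t\pi_N+\tfrac53\Delta\psi=r_2,\qquad\|(r_1,r_2)\|_{L^1_tL^2_x}\preceq\delta N+\varepsilon N^3.$$
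In the two cross terms between $W$ and $\nabla\psi$, substitute
$$\nabla\psi=\tfrac35\nabla\Delta^{-1}(r_2-\varepsilon\partial_t\pi_N)$$
and integrate by parts in time. The result is $\preceq(\delta N+\varepsilon N^3)\|\phi\|_*$.

For the remaining term, up to errors of the same size after time integration,
$$\int\nabla\psi\otimes\nabla\psi:\nabla\phi=-\int\Delta\psi\,\nabla\psi\cdot\phi\ \approx\ \tfrac35\,\varepsilon\frac d{dt}\int\pi_N\nabla\psi\cdot\phi+\tfrac35\int\pi_N\nabla\pi_N\cdot\phi.$$
The last integral vanishes, and the time derivative contributes $\preceq\varepsilon\|\phi\|_*$. This proves (2.14).

*Step 2. The dissipation.* For a symmetric traceless matrix $Z$,
$$Z:\Sigma=-\frac1{4\varepsilon^2}\int[Z:\hat A]\,\tilde q\,d\mu,\qquad\int[Z:\hat A]^2d\mu=8\eta_0|Z|^2.$$
Hence $|Z:\Sigma|\le(1+\delta)\varepsilon^{-2}\sqrt{2\eta_0\mathsf D}\,|Z|$.

Test (2.10) with $Z=\mathbb DW$, and put $X=\int_0^t\|\nabla W\|^2_{L^2}$. Up to an error $\preceq\delta N^6$,
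$$2\nu X\le\frac{2(1+\delta)}{\varepsilon^2}\Big(\eta_0X\int_0^t\!\!\int\mathsf D\Big)^{1/2}\le\nu X+\frac{(1+\delta)^2}{\kappa\varepsilon^4}\int_0^t\!\!\int\mathsf D.$$
Together with (0.3), this gives the second inequality in (2.15). ∎

## 3. Comparison with smooth flows

Planar vector fields are extended by a zero third component. We use the identity
$$\varepsilon^{-2}H(F|M_U)=\varepsilon^{-2}H(F|M)-\int u_B\cdot U+\tfrac12\int\rho|U|^2.\tag{3.1}$$
Lemma 1 also holds around $M_U$, by translation in $v$. In particular, if $h_U$ denotes the spatial density of $H(F|M_U)$, then
$$|\rho-1|+\varepsilon|u_B-\rho U|\le C(\sqrt{h_U}+h_U).\tag{3.2}$$

### 3.1. A Navier–Stokes flow that follows the gas

**Theorem 5.** *Let $0<s\le\frac12$ and let $k\ge8$ be an integer. There are $m,\alpha_1,\kappa_0>0$ such that the following holds whenever $\varepsilon^{\alpha_1}\le\kappa\le\kappa_0$. Let $u_0$ be divergence free on $\mathbb T^2$, with $\|u_0\|_{H^s}\le\kappa^{-k}$. Let $F$ be any planar renormalized solution with*
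$$\varepsilon^{-2}H(F(0)|M)\le\tfrac12\|u_0\|_{L^2}^2+\kappa^m,\qquad\|u_B(0)-u_0\|_{L^1}\le\kappa^m.\tag{3.3}$$
*Then there is a planar solution, smooth in $x$, of*
$$\partial_tU+U\cdot\nabla U+\nabla P=\nu\Delta U+\mathfrak f,\qquad\operatorname{div}U=0,\qquad U(0)=u_0*\varphi_{\kappa^{m/4}},\tag{3.4}$$
*such that, for $0\le t\le1/\kappa$,*
$$\|\mathfrak f\|_{H^k}\le\kappa^k,\qquad\varepsilon^{-2}H(F|M_U)\le\kappa^{2k},\qquad\|u_B-U\|_{L^1}\le C\kappa^k.$$

The datum $F(0)=M_{u_0}$ satisfies (3.3) for every $m$.

*Proof.* Let $V$ be given by Theorem 4. Solve (3.4) with
$$\mathfrak f=\lambda\,\Pi_{N_1}(\underline V-U),$$
where $\lambda$ and $N_1$ are chosen below. This force consists of a given smooth field and a linear damping, so the solution is global. We argue on the maximal interval in $[0,1/\kappa]$ on which $\|\mathfrak f\|_{H^k}\le\kappa^k$. The constants $C_i$ depend only on $s$ and $k$.

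*Step 1. Polynomial bounds.* Let $r=2/(1-s)>2$, so that $\|U(0)\|_{L^r}\le C\kappa^{-k}$. The local theory in $L^r$ gives a bound of the same order up to a time $t_0=\kappa^{C_0}$. The energy inequality gives a time $t_1\le t_0$ at which $\|\nabla U\|_{L^2}$ is bounded by a power of $1/\kappa$. After $t_1$, the $L^2$ norm of the vorticity grows by at most $\int\|\operatorname{curl}\mathfrak f\|_{L^2}$. Thus
$$\sup_t\|U\|_{L^r}\le\kappa^{-C_1},$$
with $C_1$ independent of $m$.

The maximum principle for the vorticity gives $\|U\|_{L^\infty}\le\kappa^{-C(m)}$. Now integrate, successively in $j$, the estimates
$$\frac d{dt}\|U\|_{\dot H^j}^2+\nu\|U\|_{\dot H^{j+1}}^2\le C\nu^{-1}\big(\|U\|_{L^\infty}^2\|U\|_{\dot H^j}^2+\|\mathfrak f\|_{H^j}^2\big).$$
They give $\|U\|_*\le\kappa^{-C'(m)}$. Once $m$ is fixed, we choose $\alpha_1$ so small that (2.1) holds and $\varepsilon^\alpha(1+\|U\|_*)^2\le\kappa^m$.

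*Step 2. The relative energy.* Put $w=V-U$ and
$$Y=\varepsilon^{-2}H(F|M)-\int V\cdot U+\tfrac12\|U\|_{L^2}^2.$$
By (2.15), $\frac12\|w\|_{L^2}^2\le Y+\kappa^m$. By (2.13), (3.1) and (1.4), $Y$ differs from $\varepsilon^{-2}H(F|M_U)$ by $O(\kappa^m)$. By (3.3),
$$Y(0)\le\tfrac12\|u_0-U(0)\|_{L^2}^2+C\kappa^m(1+\|U(0)\|_{L^\infty})\le C\kappa^{sm/2-2k}.$$

Combine (2.15), the energy identity for $U$, and (2.14) with $\phi=U$. The result is
$$Y(t)+\int_0^t\big(\nu\|\nabla w\|_{L^2}^2+\lambda\|\Pi_{N_1}\underline w\|_{L^2}^2\big)\le Y(0)+C\kappa^m+\int_0^t\Big|\int U\cdot(\underline w\cdot\nabla\underline w)\Big|.$$
By Step 1 and the Gagliardo–Nirenberg inequality, the last integrand is at most
$$\tfrac\nu2\|\nabla w\|_{L^2}^2+\kappa^{-C_2}\|\underline w\|_{L^2}^2.$$
Choose $\lambda=\kappa^{-C_2}$ and $N_1=(\lambda/\nu)^{1/2}$. The low modes of $\underline w$ are then absorbed by the damping, and the high modes by the viscosity. Therefore
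$$Y(t)\le C\kappa^{sm/2-2k},$$
with no Gronwall factor.

It follows that $\|\mathfrak f\|_{H^k}\le C\lambda N_1^k\|w\|_{L^2}\le\kappa^{sm/4-C_3}$. The same bound holds at $t=0$. For large $m$ it is less than $\frac12\kappa^k$. Since $\mathfrak f$ is continuous in time, the maximal interval is all of $[0,1/\kappa]$. The remaining bounds follow from the bound on $Y$ and from (3.2). ∎

### 3.2. The modulated entropy inequality

**Lemma 5.** *Let $F$ be a conservative renormalized solution with $H(F(0)|M)\le C\varepsilon^2$. Let $U,P$ be smooth in $x$ and Lipschitz in $t$, with $\operatorname{div}U=0$ and*
$$\partial_tU+U\cdot\nabla U+\nabla P=\mathcal R.$$
*Put $y(t)=\varepsilon^{-2}\big(H(F(t)|M_U)+\frac12\int\operatorname{tr}\mathfrak m(t)\big)$ and $y(0)=\varepsilon^{-2}H(F(0)|M_{U(0)})$. Then, for almost every $t\le T$,*
$$\begin{aligned}y(t)\le y(0)&+C\int_0^t\Big((\|\nabla U\|_{L^\infty}+\varepsilon\|\mathcal R\|_{L^\infty})y+\|\mathcal R\|_{L^2}\sqrt y+\kappa\|\nabla U\|_{L^2}^2\Big)\\&+C_T\,\varepsilon\big(\|P\|_{L^\infty}+\|\partial_tP+U\cdot\nabla P\|_{L^\infty}\big).\end{aligned}$$

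*Proof.* Differentiate the last two terms of (3.1), using the conservation of mass and momentum. With (0.3), this gives
$$\begin{aligned}y(t)+\frac1{\kappa\varepsilon^4}\int_0^t\!\!\int\mathsf D\le y(0)&-\int_0^t\!\!\int(\mathcal R-\nabla P)\cdot(u_B-\rho U)\\&-\frac1{\varepsilon^2}\int_0^t\!\!\int\nabla U:\Big(\int(v-\varepsilon U)^{\otimes2}F\,dv+\mathfrak m\Big).\end{aligned}$$
Since $\nabla U$ is traceless, (1.4) bounds the last term by
$$C\int_0^t\|\nabla U\|_{L^\infty}y+C\varepsilon^{-2}\int_0^t\!\!\int|\nabla U|\sqrt{\mathsf D}.$$
Young's inequality absorbs $\mathsf D$ into the left side. The term containing $\mathcal R$ is bounded by (3.2). For the pressure, conservation of mass gives
$$\int\nabla P\cdot(u_B-\rho U)=\frac d{dt}\int P(\rho-1)-\int(\partial_tP+U\cdot\nabla P)(\rho-1),$$
and $\|\rho-1\|_{L^1}\le C\varepsilon$ by (1.4). ∎

## 4. Proof of the Main Theorems

Theorem 1 was proved as Theorem 4. Let $\mathsf K$ denote the Biot–Savart kernel on $\mathbb T^2$.

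**Theorem 6.** *Consider data $u_0^\varepsilon$ of one of the following two kinds.*

- *A divergence-free field $u_0\in L^2(\mathbb T^2)$ is given, with vorticity $\omega_0$. If $u_0\in H^s$ for some $s>0$, put $u_0^\varepsilon=u_0$. Otherwise put $u_0^\varepsilon=u_0*\varphi_\kappa$.*
- *Distinct points $z_i^0$ and numbers $\Gamma_i>0$ are given, finitely many. Put $u_0^\varepsilon=\mathsf K*\sum_i\Gamma_i\varphi_\kappa(\cdot-z_i^0)$.*

*There are $m,\alpha_1>0$ with the following property. Let $\kappa\to0$ with $\kappa\ge\varepsilon^{\alpha_1}$, and let $F^\varepsilon$ be any planar renormalized solutions satisfying (3.3) with $u_0^\varepsilon$. Then the following hold for every $T<\infty$.*

*(a) Suppose $\omega_0$ is the sum of a nonnegative measure and an $L^1$ function. Along a subsequence, $u_B\to u$ in $C([0,T];L^1)$, where $u\in L^\infty_tL^2_x$ is a weak solution of (0.2) with datum $u_0$.*

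*(b) Suppose $\omega_0\in L^p$, $1\le p<\infty$. Then, in addition, $\omega=\operatorname{curl}u$ is transported by the regular Lagrangian flow of $u$, and*
$$\sup_{t\le T}\|\omega_B(t)-\omega(t)\|_{L^p}\to0.$$

*(c) For data of the second kind, $\omega_B(t)\to\sum_i\Gamma_i(\delta_{z_i(t)}-1)$ weakly as measures, uniformly on $[0,T]$, where*
$$\dot z_i=\sum_{j\ne i}\Gamma_j\mathsf K(z_i-z_j),\qquad z_i(0)=z_i^0.$$

*Proof.* In every case Theorem 5 applies with $k=8$ and a suitable $s$. Let $U^\varepsilon$ be the resulting flow. Then $\|u_B-U^\varepsilon\|_{L^1}\le C\kappa^8$, and therefore
$$\|\omega_B-\varphi_\kappa*\operatorname{curl}U^\varepsilon\|_{L^\infty}\le C\kappa^5.$$
So it suffices to study $U^\varepsilon$. Let $S^\varepsilon(t)$ be the solution operator of
$$\partial_t\xi+U^\varepsilon\cdot\nabla\xi=\nu\Delta\xi.$$
It preserves positivity and equi-integrability, and it is a contraction on every $L^p$. By Duhamel's formula,
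$$\big\|\operatorname{curl}U^\varepsilon(t)-S^\varepsilon(t)\operatorname{curl}U^\varepsilon(0)\big\|_{L^\infty}\le CT\kappa^8.\tag{4.1}$$

*(a)* The fields $U^\varepsilon$ are bounded in $L^\infty_tL^2_x$, and their vorticities are bounded in $L^\infty_tL^1_x$. By (3.4) and the Aubin–Lions lemma, a subsequence converges in $C([0,T];L^1)$.

By (4.1), the vorticity is the sum of a nonnegative function and an equi-integrable family. Under exactly these conditions, the compactness theorem of Delort and Vecchi–Wu [De, VW] states that $(U_1^\varepsilon)^2-(U_2^\varepsilon)^2$ and $U_1^\varepsilon U_2^\varepsilon$ converge in distributions to the corresponding expressions in $u$. These are the only nonlinear quantities in the weak form of (3.4).

*(b)* We follow the linear argument behind [CCS]. By (4.1) and equi-integrability, $\omega\in L^\infty_tL^p_x$. Hence $u$ has a measure-preserving regular Lagrangian flow $X_t$, and bounded distributional solutions of its transport equation are unique. This is due to [DL2] for $p>1$ and to [BoC, CNSS] for $p=1$. The results for $p=1$ are stated in the whole space; their proofs apply on the torus, where the kernel differs from the planar one by a smooth function near the origin.

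Let $\xi_0$ be bounded. Since $U^\varepsilon\to u$ in $L^1$, every weak limit of $S^\varepsilon\xi_0$ solves the transport equation. So it equals $\xi_0\circ X_t^{-1}$. This limit is continuous in time with values in $L^2$ and has norm $\|\xi_0\|_{L^2}$, whereas $\|S^\varepsilon(t)\xi_0\|_{L^2}\le\|\xi_0\|_{L^2}$. The convergence is therefore strong in $C([0,T];L^2)$, and by boundedness in $C([0,T];L^p)$.

By density and contraction, the same holds for all $\xi_0\in L^p$. Now apply (4.1), noting that $\operatorname{curl}U^\varepsilon(0)\to\omega_0$ in $L^p$.

*(c)* We use the moment method of Marchioro–Pulvirenti [MP]. The points $z_i$ do not collide, because their energy is conserved and all $\Gamma_i$ are positive. Put
$$\varrho=S^\varepsilon(t)\Big(\operatorname{curl}U^\varepsilon(0)+\sum_i\Gamma_i\Big)\ge0.$$
By (4.1), $U^\varepsilon=\mathsf K*\varrho+O(\kappa)$ uniformly. Since $\mathsf K$ is odd, every smooth $\phi$ satisfies
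$$\frac d{dt}\int\phi\varrho=\int\partial_t\phi\,\varrho+\frac12\iint\mathsf K(x-x')\cdot\big(\nabla\phi(x)-\nabla\phi(x')\big)\varrho(x)\varrho(x')+O(\kappa).$$
The integrand in the double integral is a bounded kernel times $\varrho\otimes\varrho$.

Take cutoffs $\chi_i=\chi(x-z_i(t))$ with disjoint supports, equal to $1$ on small discs around the $z_i$. Define
$$m_i=\int\chi_i\varrho,\qquad I=\int\Big(\sum_i\chi_i|x-z_i|^2+1-\sum_i\chi_i\Big)\varrho.$$
The mass outside the discs is $O(I)$, so $|\dot m_i|\le C(I+\kappa)$.

In $\dot I$, pairs in the same disc contribute $O(I)$, because $\mathsf K(x)\cdot x=O(|x|^2)$. Pairs in different discs cancel the time derivative of the test function, by the equation for $z_i$, up to $O(I+\sum_j|m_j-\Gamma_j|)$. All other pairs contribute $O(I)$. Gronwall's inequality gives
$$I+\sum_j|m_j-\Gamma_j|\le C_T\kappa,$$
which proves (c). ∎

**Theorem 7.** *Let $u\in L^\infty(0,T;H^1(\mathbb T^3))$ be a weak solution of (0.2), continuous in time with values in $L^2$, such that*
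$$|u(t,x)-u(t,x')|\le\varpi(|x-x'|),\qquad\int_0^1\frac{dr}{\varpi(r)}=\infty,$$
*where $\varpi$ is concave and increasing, with $\varpi(0)=0$. Let $F$ be any conservative renormalized solution, with arbitrary $\kappa>0$. Put*
$$\ell_0=\big(\varepsilon^{-2}H(F(0)|M_{u(0)})+\kappa\big)^{1/2}+\varepsilon^{1/4}.$$
*There are constants $C_*$ and $C$, depending only on $u$, $\varpi$ and $T$, with the following property. If $\ell_0$ is small, and $\ell$ solves $\dot\ell=C_*\varpi(\ell)$ with $\ell(0)=\ell_0$, then*
$$\varepsilon^{-2}H(F(t)|M_{u(t)})\le C\ell(t)^2,\qquad\|u_B(t)-u(t)\|_{L^1}\le C\ell(t),\qquad0\le t\le T.$$
*Moreover $\ell(T)\to0$ as $\ell_0\to0$.*

*Proof.* The last claim follows from the Osgood condition. By (3.1) and (3.2), bounded fields $U_1,U_2$ satisfy
$$H(F|M_{U_1})\le C\big(H(F|M_{U_2})+\varepsilon^2\|U_1-U_2\|_{L^2}^2\big).\tag{4.2}$$
In particular $H(F(0)|M)\le C\varepsilon^2$.

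Apply Lemma 5 with $U=u*\varphi_{\ell(t)}$ and $P=p*\varphi_{\ell(t)}$. Then
$$\mathcal R=\operatorname{div}\big(U\otimes U-(u\otimes u)*\varphi_\ell\big)+\dot\ell\,\partial_\ell(u*\varphi_\ell).$$
An increment of $u$ at distance $\ell$ is $O(\varpi(\ell))$ in $L^\infty$ and $O(\ell)$ in $L^2$. The commutator is quadratic in such increments [CET]. So, for $C_*\ge1$,
$$\|\nabla U\|_{L^\infty}\le C\frac{\varpi(\ell)}\ell,\qquad\|\mathcal R\|_{L^2}\le CC_*\varpi(\ell),\qquad\|\mathcal R\|_{L^\infty}\le CC_*\frac{\varpi(\ell)^2}\ell,$$
with $C$ independent of $C_*$.

Since $u$ is bounded in $L^\infty\cap H^1$, the functions $\partial_tu$, $\nabla p$ and $\partial_tp$ are bounded in $L^2$. The pressure term in Lemma 5 is thus at most $CC_*\varepsilon\ell_0^{-3/2}$. This is less than $\ell_0^2$ when $\ell_0$ is small. By (4.2), $y(0)\le C\ell_0^2$. Hence, for small $\ell_0$,
$$y(t)\le C\ell_0^2+C\int_0^t\Big(\frac{\varpi(\ell)}\ell\,y+C_*\varpi(\ell)\sqrt y\Big)dt'.$$

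If $B\ell^2$ is substituted for $y$, the right side equals
$$C\ell_0^2+\frac C2\Big(\frac B{C_*}+\sqrt B\Big)\big(\ell(t)^2-\ell_0^2\big).$$
This is strictly less than $B\ell(t)^2$ if we choose $C_*\ge C$ and then $B$ large. The right side is monotone in $y$, so comparison gives $y\le B\ell^2$ almost everywhere.

Now (4.2) and (3.2) give the two estimates. They extend to every $t$ by lower semicontinuity. ∎

**Remark 3.** Planar solutions with bounded vorticity satisfy the hypotheses with $\varpi(r)=Cr\log(1/r)$ for small $r$ [Y]. In this case $\ell(t)\le C\ell_0^{\exp(-Ct)}$. The localized Yudovich solutions treated in [KL] also satisfy them [CS]. For all these solutions, the curl of $u_B*\varphi_r$ with $r=\ell(T)^{1/5}$ converges to the Euler vorticity in $C([0,T];L^p)$ for every $p<\infty$. Indeed, it differs from the mollified Euler vorticity by at most $Cr^{-4}\ell(T)$.
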